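\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\newcommand{\dB}{\dot{B}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wto}{\rightharpoonup}

\begin{document}
\title[Unconditional uniqueness for the planar Navier--Stokes flow]
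{Sharp unconditional uniqueness for the Navier--Stokes equations on the whole plane with vorticity of finite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A weak solution of the unforced Navier--Stokes equations on $\R^2$ is shown to be smooth for positive times, and determined by its initial datum, as soon as its vorticity stays bounded in the space of finite measures. No smallness, sign, norm continuity or smoothing is assumed. The condition is sharp: every initial measure admits infinitely many weak solutions whose vorticity lies in $L^\infty_tL^{1,\infty}_x$ and in $L^p_tL^1_x$ for all $p<\infty$.
\end{abstract}
\maketitle

\section{Introduction}
We study the unforced incompressible Navier--Stokes equations on $\R^2$, written for the vorticity $\omega=\curl u=\partial_1u_2-\partial_2u_1$:
\begin{align}\label{eq:NS}
    \partial_t\omega-\Delta\omega+u\cdot\nabla\omega=0,
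    \qquad u=K*\omega,
    \qquad \omega(0)=\mu.
\end{align}
Here $K(x)=x^\perp/(2\pi|x|^2)$ with $x^\perp=(-x_2,x_1)$, and $\mu$ belongs to the space $\M$ of finite signed Borel measures on $\R^2$. We call the total variation $\n{\omega(t)}_{\M}$ the mass. Like the energy, the mass is scale invariant and does not increase along smooth flows. Our purpose is to decide whether a bound on the mass, with no other information, identifies the solution.

We begin with what is known about such unconditional uniqueness statements. In dimensions $n\geq3$, mild solutions are unique in $C([0,T);L^n(\R^n))$, by Furioli--Lemari\'e-Rieusset--Terraneo \cite{FLT} and Lions--Masmoudi \cite{LM}. Fujii \cite{F1} showed that this fails in slightly larger critical spaces.

These uniqueness proofs break down for $n=2$, because at critical regularity $u\otimes u$ is at best integrable. Uniqueness survives in spaces with summation index $1$, such as $C([0,T);L^{2,1}(\T^2))$; see \cite{LR,Ra}. The case of $C([0,T);L^2)$ is recorded as open in \cite{CH}, and we do not address it. For steady flows on $\R^2$, Fujii \cite{F2} observed that small solutions are unique in $\dB^0_{2,1}$, and he proved that for every $q>1$ some small force produces two small solutions in $\dB^0_{2,q}$. The cause is the interaction of two high frequencies that generates a low one. That paper is our starting point. A vorticity in $\M$ places the velocity only in $\dB^0_{2,\infty}$, the largest space of this scale.

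Nevertheless, \eqref{eq:NS} has a complete theory within the class of solutions that are regular for $t>0$. Existence for every $\mu\in\M$ is due to Cottet \cite{Co} and Giga--Miyakawa--Osada \cite{GMO}. Uniqueness was proved for measures with small atomic part in \cite{GMO,Ka}, for $\mu\in L^1$ by Ben-Artzi \cite{BA} and Brezis \cite{Br}, for one point vortex by Gallay--Wayne \cite{GW}, and for all $\mu\in\M$ by Gallagher--Gallay \cite{GG}. We denote this solution by $S(t)\mu$. All these theorems presuppose a smoothing effect. For instance, \cite{GG} assumes $\omega\in C((0,T);L^1\cap L^\infty)$ in addition to bounded mass. The uniqueness theorems for distributional solutions in \cite{FHM,BRZ} likewise require additional space-time integrability of $\nabla\omega$ or of $\omega$.

Weak solutions need not have any such smoothing. After the work of Buckmaster--Vicol \cite{BV} in three dimensions, Cheskidov--Luo constructed non-unique solutions on $\T^2$ with $u\in L^1_tW^{1,q}_x$, $q<\infty$, in \cite{CL1}, and with $u\in C_tW^{s,1}_x$, $s<1$, in \cite{CL2}. To our knowledge, uniqueness has remained undecided for $\omega\in L^p_tL^1_x$ with any $1<p\leq\infty$, and even for $\omega\in C_tL^1_x$. We settle all these cases.

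We use the weak formulation of Delort \cite{De} and Schochet \cite{Sc}. For $\varphi\in C_c^\infty(\R^2)$ and $\nu\in\M$, put
\begin{align*}
    H_\varphi(x,y)&:=\tfrac12K(x-y)\cdot\bigl(\nabla\varphi(x)-\nabla\varphi(y)\bigr)\quad(x\neq y),\qquad H_\varphi(x,x):=0,\\
    \mathcal N(\nu,\varphi)&:=\iint H_\varphi(x,y)\,d\nu(x)\,d\nu(y).
\end{align*}

\begin{df}\label{df:weak}
Let $0<T<\infty$. A weak solution of \eqref{eq:NS} is a weak-$*$ measurable map $\omega:(0,T)\to\M$ with $\int_0^T\n{\omega(t)}_\M^2\,dt<\infty$ such that
\begin{align*}
    \langle\mu,\varphi(0)\rangle+\int_0^T\Bigl(\langle\omega(t),(\partial_t+\Delta)\varphi(t)\rangle+\mathcal N(\omega(t),\varphi(t))\Bigr)dt=0
\end{align*}
for all $\varphi\in C_c^\infty([0,T)\times\R^2)$. It has \emph{bounded mass} if $\esssup_t\n{\omega(t)}_\M<\infty$.
\end{df}

When $u$ is locally square integrable, this is the usual distributional formulation for the velocity; see Lemma \ref{lemm:stress}. Our first theorem removes the regularity hypothesis from the theorem of Gallagher and Gallay.

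\begin{thm}\label{thm:main}
Let $\mu\in\M$, and let $\omega$ be a weak solution of \eqref{eq:NS} with bounded mass. Then $\omega(t)=S(t)\mu$ for almost every $t\in(0,T)$.
\end{thm}

In particular, uniqueness holds in $L^\infty(0,T;L^1)$ and in $C([0,T];L^1)$, and the only unforced steady flow with vorticity in $\M$ is zero. Our second theorem shows that neither the norm in time nor the norm in space can be relaxed.

\begin{thm}\label{thm:sharp}
There is an absolute constant $c>0$ with the following property. For every $\mu\in\M$ and $0<T<\infty$, \eqref{eq:NS} has infinitely many weak solutions of the form $\omega(t)=S(t)\mu+\curl v(t)$, where $v\in C([0,T];L^{4/3})$ is divergence-free, vanishes for $t\notin[T/3,2T/3]$, and satisfies
\begin{gather}
    \int_0^T\exp\Bigl(c\n{\curl v(t)}_{L^1}+c\n{v(t)}_{\dB^0_{2,1}}\Bigr)dt<\infty,\label{eq:exp}\\
    \esssup_{0<t<T}\Bigl(\n{\curl v(t)}_{L^{1,\infty}}+\n{v(t)}_{\dB^0_{2,\infty}}\Bigr)<\infty.\label{eq:weaktype}
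\end{gather}
\end{thm}

Hence \emph{weak solutions are unique in the class $\omega\in L^p(0,T;L^1(\R^2))$ if and only if $p=\infty$}. Taking $\mu=0$, we also see that a bound for the velocity in $L^\infty_t\dB^0_{2,\infty}$ does not imply uniqueness.

Theorem \ref{thm:main} identifies limits of approximations for which no smoothing estimate is available. For nonnegative vorticities, such as systems of point vortices of one sign, consistency and a mass bound already give convergence.

\begin{cor}\label{cor:approx}
Let $\mu\in\M$, and let $\omega_n:[0,T)\to\M$ be nonnegative and weak-$*$ measurable with $\sup_{n,t}\n{\omega_n(t)}_\M<\infty$. Assume that
\begin{align*}
    \langle\omega_n(t)-\mu,\varphi\rangle-\int_0^t\bigl(\langle\omega_n(s),\Delta\varphi\rangle+\mathcal N(\omega_n(s),\varphi)\bigr)ds\to0
\end{align*}
for all $t\in[0,T)$ and $\varphi\in C_c^\infty(\R^2)$. Then $\omega_n(t)$ converges weakly-$*$ to $S(t)\mu$ for every $t\in(0,T)$.
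\end{cor}

Let us describe the proofs. The nonlinear term in \eqref{eq:NS} is the double divergence of a \emph{trace-free} stress, and this stress can be chosen in two ways. One choice spreads each pair interaction along the segment joining the two points, as Irving and Kirkwood \cite{IK} did for particle systems. Its mass is at most $\n{\omega}_\M^2$. The other choice is the symmetric part of $u\otimes u^\perp$, whose mass is at most $\n{u}_{L^2}^2$.

Let $w$ be the difference between the velocities of $\omega$ and $S(t)\mu$. An energy estimate for $w$ in $H^{-1}$ pairs the stress $\sigma$ with, roughly, $\nabla^2\Delta^{-2}\curl w$. The kernel of $\nabla^2\Delta^{-2}$ has a logarithmic singularity, but the singular part is a multiple of the identity matrix, so $\sigma$ does not see it. Up to lower order terms, we get
\begin{align}\label{eq:idea}
    \frac12\frac{d}{dt}\n{w}_{H^{-1}}^2+\n{w}_{L^2}^2\leq m(\curl w)\,\n{\sigma}_\M,
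\end{align}
where $m$ is a local mass. This way of extracting an $L^2$ bound from $L^1$ data is familiar from inequalities of Bourgain--Brezis type; see \cite{BB,Ma}. We use \eqref{eq:idea} twice. With the first stress it shows that $w\in L^2_{t,x}$, whatever the size of the mass. With the second stress the right-hand side becomes $m(\curl w)\n{w}_{L^2}^2$, and the dissipation absorbs it if the local mass is small. This controls the interaction that causes non-uniqueness in \cite{F2}.

The local mass need not be small, since a weak solution could create mass at small scales. We therefore consider the set of singular times and choose a time in it at which the mass is almost maximal. By \cite{GG}, the mass does not increase on intervals of regularity. Thus very little mass can be created near the chosen time, and the local argument shows that this time is not singular.

Theorem \ref{thm:sharp} is proved by convex integration. We take from Bru\`e--Colombo--Kumar \cite{BCK}, who treated the Euler equations, the idea of cancelling an error by Lamb--Chaplygin dipoles that are active one at a time and whose momentum varies along the path. Accelerating building blocks and temporal correctors also appear in \cite{CL1,CL2}. Our observation concerns the viscosity. A dipole of strength $\Gamma$ carries a stress of order $\Gamma^2$ and makes a viscous error of order $\Gamma$, regardless of its radius. So a single large value of $\Gamma$ serves at all stages of the iteration. Each stage then adds a bounded mass, on a set of times whose measure decays geometrically.

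Section \ref{sec:pre} contains notation and basic lemmas. Section \ref{sec:local} treats uniqueness for short times, and Section \ref{sec:pf} deduces Theorem \ref{thm:main} and Corollary \ref{cor:approx}. The iteration step is built in Section \ref{sec:dipole} and applied in Section \ref{sec:pf2}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}
For vectors $a,b$ we set $a\odot b:=\frac12(a\otimes b+b\otimes a)$. Matrices carry the Frobenius norm, so that $|a\odot b|\leq|a||b|$, and $A^\circ$ is the trace-free part of $A$. The matrix $a\odot a^\perp$ is trace-free. We write $\nabla^\perp=(-\partial_2,\partial_1)$, $Dv=\frac12(\nabla v+\nabla v^{\rm T})$ and $\div\div\sigma=\sum_{i,j}\partial_i\partial_j\sigma_{ij}$. The Helmholtz projection is $\mathbb P$, and $G_s(x)=(4\pi s)^{-1}e^{-|x|^2/4s}$ is the heat kernel. The symbol $\wto$ means convergence against $C_0(\R^2)$. We use the norms
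\begin{align*}
    \n{f}_{H^s}:=\n{(1-\Delta)^{s/2}f}_{L^2},\qquad
    \n{f}_{\dB^0_{2,q}}:=\bigl\|\{\n{\Delta_jf}_{L^2}\}_{j\in\Z}\bigr\|_{\ell^q},
\end{align*}
where $\Delta_j$ are the homogeneous Littlewood--Paley projections.

\subsection{Regular solutions}
We rely on the following known result. Part (1) is from \cite{GMO}, with the $L^\infty$ bound in the form given in \cite{CaL}. Part (2) is the main theorem of \cite{GG}.

\begin{thm}\label{thm:GG}
Let $\mu\in\M$.
\begin{enumerate}
\item There is a solution $S(\cdot)\mu\in C((0,\infty);L^1\cap L^\infty)$ of the equation in \eqref{eq:NS}, smooth for $t>0$, such that $S(t)\mu\wto\mu$ as $t\downarrow0$ and
\begin{align*}
    \n{S(t)\mu}_{L^1}\leq\n{\mu}_\M,\qquad\n{S(t)\mu}_{L^\infty}\leq Ct^{-1}\n{\mu}_\M.
\end{align*}
\item If a solution $\omega\in C((0,T);L^1\cap L^\infty)$ is bounded in $L^1$ and $\omega(t)\wto\mu$ as $t\downarrow0$, then $\omega(t)=S(t)\mu$ on $(0,T)$.
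\end{enumerate}
\end{thm}

In the class of (2) we have $u\omega\in C((0,T);L^1\cap L^\infty)$, so the weak and mild formulations are equivalent for positive times. By (2), $S$ is a semigroup and commutes with the scaling $\omega\mapsto\lambda^2\omega(\lambda^2t,\lambda x)$. Since $H_\varphi$ is bounded, $S(\cdot)\mu$ is a weak solution in the sense of Definition \ref{df:weak}.

Let $\omega$ be a weak solution with $\esssup_t\n{\omega(t)}_\M\leq N$. For each $\varphi\in C_c^\infty(\R^2)$, the function $\langle\omega(\cdot),\varphi\rangle$ agrees almost everywhere with a Lipschitz function. After a change on a null set, $\omega$ is therefore weak-$*$ continuous on $[0,T)$, $\n{\omega(t)}_\M\leq N$ for every $t$, and
\begin{align}\label{eq:integrated}
    \langle\omega(t)-\mu,\varphi\rangle=\int_0^t\bigl(\langle\omega(s),\Delta\varphi\rangle+\mathcal N(\omega(s),\varphi)\bigr)ds\qquad(0\leq t<T).
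\end{align}
We always use this representative. Then $\omega(t_1+\cdot)$ is a weak solution with datum $\omega(t_1)$ for every $t_1\in[0,T)$.

\subsection{Elementary lemmas}
The first lemma provides the two stresses. Its second part is the identity underlying \cite{De,Sc}.

\begin{lemm}\label{lemm:stress}
Let $\nu\in\M$.
\begin{enumerate}
\item There is a measure $\sigma[\nu]$, with values in the trace-free symmetric matrices, such that $\n{\sigma[\nu]}_\M\leq\n{\nu}_\M^2$ and $\mathcal N(\nu,\varphi)=\int\nabla^2\varphi:d\sigma[\nu]$ for all $\varphi\in C_c^\infty(\R^2)$.
\item If $u=K*\nu\in L^2_{\rm loc}$, then $\nu$ has no atoms, and $\mathcal N(\nu,\varphi)=\int\nabla^2\varphi:(u\odot u^\perp)\,dx$ for all $\varphi\in C_c^\infty(\R^2)$.
\end{enumerate}
\end{lemm}
\begin{proof}
With $e=(x-y)/|x-y|$, we have
\begin{align*}
    H_\varphi(x,y)=\frac1{4\pi}\int_0^1\nabla^2\varphi(y+s(x-y)):(e\odot e^\perp)\,ds.
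\end{align*}
Hence (1) holds if we define, for matrix fields $\Phi\in C_0(\R^2)$,
\begin{align*}
    \int\Phi:d\sigma[\nu]:=\frac1{4\pi}\iint_{x\neq y}\int_0^1\Phi(y+s(x-y)):(e\odot e^\perp)\,ds\,d\nu(x)\,d\nu(y).
\end{align*}

For (2), take $\phi\in C_c^\infty(B_1)$ with $\phi(0)=1$. Since $\nu=\curl u$,
\begin{align*}
    |\nu(\{x_0\})|=\lim_{r\to0}\bigl|\langle\nu,\phi((\cdot-x_0)/r)\rangle\bigr|\leq\lim_{r\to0}\n{u}_{L^2(B_r(x_0))}\n{\nabla\phi}_{L^2}=0.
\end{align*}
Let $\nu_\varepsilon$ and $u_\varepsilon$ be standard mollifications. The oddness of $K$ and the identity $\div(u_\varepsilon\otimes u_\varepsilon)=\frac12\nabla|u_\varepsilon|^2+\nu_\varepsilon u_\varepsilon^\perp$ give
\begin{align*}
    \mathcal N(\nu_\varepsilon,\varphi)=\int\nu_\varepsilon u_\varepsilon\cdot\nabla\varphi\,dx
    =\int\div(u_\varepsilon\otimes u_\varepsilon)\cdot\nabla^\perp\varphi\,dx
    =\int\nabla^2\varphi:(u_\varepsilon\odot u_\varepsilon^\perp)\,dx.
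\end{align*}
The right-hand side converges because $u_\varepsilon\to u$ in $L^2_{\rm loc}$. On the left, $H_\varphi$ is bounded and continuous off the diagonal, and the diagonal is a null set for $|\nu|\otimes|\nu|$. Thus $\mathcal N(\nu_\varepsilon,\varphi)\to\mathcal N(\nu,\varphi)$ by dominated convergence.
\end{proof}

\begin{lemm}\label{lemm:mass}
Let $\mu\in\M$ have no atoms, and let $\varepsilon\geq0$. Suppose that $\nu(t)\wto\mu$ as $t\downarrow0$ and $\limsup_{t\downarrow0}\n{\nu(t)}_\M\leq\n{\mu}_\M+\varepsilon$. Then for every $\eta>0$ there are $\delta,t_*>0$ such that
\begin{align*}
    \sup_{x\in\R^2}|\nu(t)|(B_\delta(x))\leq\varepsilon+\eta\qquad(0<t\leq t_*).
\end{align*}
\end{lemm}
\begin{proof}
Choose $L$ and $\delta$ so that $F_0:=\{|x|\geq L\}$ and all closed balls of radius $2\delta$ have $|\mu|$-measure at most $\eta/2$. There are finitely many such balls $F_1,\dots,F_k$ such that every $B_\delta(x)$ lies in one of $F_0,\dots,F_k$. The variation on an open set is weak-$*$ lower semicontinuous. Hence, for each $i$,
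\begin{align*}
    \limsup_{t\downarrow0}|\nu(t)|(F_i)\leq\n{\mu}_\M+\varepsilon-|\mu|(\R^2\setminus F_i)\leq\varepsilon+\eta/2,
\end{align*}
and the claim follows.
\end{proof}

\begin{lemm}\label{lemm:antidiv}
Let $f\in L^1(\R^2;\R^2)$ be even, supported in $\overline{B_\varrho}$, and of mean zero. Then there is a symmetric matrix field $\mathcal Rf$ such that $\div\mathcal Rf-f$ is a gradient and $\n{\mathcal Rf}_{L^1}\leq C\varrho\n{f}_{L^1}$.
\end{lemm}
\begin{proof}
Let $\Delta^{-1}$ be the logarithmic potential, and set
\begin{align*}
    \mathcal Rf(x):=2D\Delta^{-1}f(x)=\frac1\pi\int\frac{(x-y)\odot f(y)}{|x-y|^2}\,dy.
\end{align*}
Then $\div\mathcal Rf=f+\nabla\div\Delta^{-1}f$. The integral of $|\mathcal Rf|$ over $B_{2\varrho}$ is at most $C\varrho\n{f}_{L^1}$. The moments of $f$ of order zero and one vanish, so Taylor's formula gives $|\mathcal Rf(x)|\leq C\varrho^2|x|^{-3}\n{f}_{L^1}$ for $|x|\geq2\varrho$.
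\end{proof}

\section{Uniqueness for short times}\label{sec:local}
This section is devoted to the following statement.

\begin{prop}\label{prop:local}
Let $\omega$ be a weak solution of \eqref{eq:NS} with bounded mass.
\begin{enumerate}
\item For almost every $t\in(0,T)$, the measure $\omega(t)$ has no atoms.
\item If $\mu$ has no atoms and $\limsup_{t\downarrow0}\n{\omega(t)}_\M\leq\n{\mu}_\M+\frac14$, then $\omega(t)=S(t)\mu$ for all sufficiently small $t>0$.
\end{enumerate}
\end{prop}

\subsection{The heat equation with a trace-free stress}
We measure the local mass of $\zeta\in\M$ by
\begin{align*}
    m(\zeta):=\sup_{x\in\R^2}\int\min\{1,|x-y|^{-2}\}\,d|\zeta|(y).
\end{align*}

\begin{lemm}\label{lemm:kernel}
For $h>0$ and $\zeta\in\M$, let $Q_h\zeta:=\nabla^2(-\Delta)^{-1}(1-\Delta)^{-1}e^{h\Delta}\zeta$. Then $Q_h\zeta$ is bounded and continuous, and
\begin{align*}
    \sup_{x\in\R^2}|(Q_h\zeta)^\circ(x)|\leq m(\zeta).
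\end{align*}
\end{lemm}
\begin{proof}
From $a^{-1}(1+a)^{-1}=\int_0^\infty(1-e^{-s})e^{-sa}\,ds$ we obtain
\begin{align*}
    Q_h\zeta=\int_0^\infty(1-e^{-s})\,\nabla^2G_{s+h}*\zeta\,ds.
\end{align*}
The integral converges uniformly, since $\n{\nabla^2G_s}_{L^\infty}\leq Cs^{-2}$. We have $(\nabla^2G_s)^\circ=(x\otimes x)^\circ G_s/(4s^2)$, which vanishes at $x=0$. For $x\neq0$, we use $1-e^{-s}\leq\min\{1,s+h\}$ to find
\begin{align*}
    \int_0^\infty(1-e^{-s})|(\nabla^2G_{s+h})^\circ(x)|\,ds
    &\leq\frac{|x|^2}{16\pi}\int_0^\infty\min\{1,s\}\,s^{-3}e^{-|x|^2/4s}\,ds\\
    &\leq\min\Bigl\{\frac1{4\pi},\frac1{\pi|x|^2}\Bigr\}.
\end{align*}
It remains to convolve with $|\zeta|$.
\end{proof}

\begin{lemm}\label{lemm:energy}
Let $\zeta:[0,T)\to\M$ be bounded and weak-$*$ continuous, and suppose that
\begin{align*}
    \partial_t\zeta-\Delta\zeta=\div\div(\sigma+F),\qquad\zeta(0)=0,
\end{align*}
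in the sense of distributions. Here $F\in L^1(0,T;L^2)$, and $\sigma(t)$ is a weak-$*$ measurable family of trace-free matrix-valued measures with $\int_0^T\n{\sigma}_\M\,dt<\infty$. Then $w:=K*\zeta$ belongs to $L^\infty(0,T;H^{-1})\cap L^2(0,T;L^2)$, and for all $t<T$,
\begin{equation}\label{eq:energy}
\begin{split}
    &\frac12\n{w(t)}_{H^{-1}}^2+\int_0^t\n{w}_{L^2}^2\,ds\\
    &\qquad\leq\int_0^t\Bigl(\n{w}_{H^{-1}}^2+m(\zeta)\n{\sigma}_\M+\n{F}_{L^2}\n{w}_{H^{-1}}\Bigr)ds.
\end{split}
\end{equation}
\end{lemm}
\begin{proof}
For $h>0$, let $\Lambda_h$ be the Fourier multiplier with symbol $|\xi|^{-1}(1+|\xi|^2)^{-1/2}e^{-h|\xi|^2/2}$. The source $\Lambda_h\div\div(\sigma+F)$ lies in $L^1(0,T;H^k)$ for every $k$. By Duhamel's formula for $\zeta$, the function $z_h:=\Lambda_h\zeta$ is the solution of the heat equation with this source and zero datum. It therefore satisfies the energy equality
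\begin{align*}
    \frac12\n{z_h(t)}_{L^2}^2+\int_0^t\n{\nabla z_h}_{L^2}^2\,ds
    =\int_0^t\Bigl(\int Q_h\zeta:d\sigma+\int Q_h\zeta:F\,dx\Bigr)ds.
\end{align*}
Since $\sigma$ is trace-free, Lemma \ref{lemm:kernel} bounds the first inner integral by $m(\zeta)\n{\sigma}_\M$. A comparison of symbols gives $\n{Q_h\zeta}_{L^2}\leq\n{z_h}_{L^2}$. Consequently,
\begin{align*}
    &\frac12\n{z_h(t)}_{L^2}^2+\int_0^t\n{z_h}_{H^1}^2\,ds\\
    &\qquad\leq\int_0^t\Bigl(\n{z_h}_{L^2}^2+m(\zeta)\n{\sigma}_\M+\n{F}_{L^2}\n{z_h}_{L^2}\Bigr)ds.
\end{align*}
By Gronwall's inequality, both sides are bounded uniformly in $h$ and $t$. As $|\widehat w|=|\widehat\zeta|/|\xi|$, the norms $\n{z_h}_{L^2}$ and $\n{z_h}_{H^1}$ increase to $\n{w}_{H^{-1}}$ and $\n{w}_{L^2}$ when $h\downarrow0$. Monotone convergence yields the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Let $N:=\sup_t\n{\omega(t)}_\M$, and put
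\begin{align*}
    \bar\omega(t):=S(t)\mu,\quad\bar u:=K*\bar\omega,\quad\zeta:=\omega-\bar\omega,\quad w:=K*\zeta,\quad Y(t):=\n{w(t)}_{H^{-1}}^2.
\end{align*}

\emph{Step 1: square integrability.}
By Lemma \ref{lemm:stress}(1), we may apply Lemma \ref{lemm:energy} with $\sigma=\sigma[\omega]-\sigma[\bar\omega]$ and $F=0$. Here $m(\zeta)\leq2N$ and $\n{\sigma}_\M\leq2N^2$. Gronwall's inequality gives
\begin{align}\label{eq:apriori}
    Y(t)+\int_0^t\n{w}_{L^2}^2\,ds\leq C(N,T)\,t\qquad(0<t<T).
\end{align}
Since $\bar u(t)\in L^\infty$, we have $K*\omega(t)=\bar u(t)+w(t)\in L^2_{\rm loc}$ for almost every $t$. Assertion (1) now follows from Lemma \ref{lemm:stress}(2).

\emph{Step 2: smallness near $t=0$.}
From here on we assume the hypotheses of (2). Splitting the Biot--Savart integral at distance $\delta$ gives
\begin{align*}
    |\bar u(t,x)|\leq C\n{\bar\omega(t)}_{L^\infty}^{1/2}\n{\bar\omega(t)}_{L^1(B_\delta(x))}^{1/2}+\frac{N}{2\pi\delta}.
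\end{align*}
Lemma \ref{lemm:mass} applies to $\bar\omega$ with $\varepsilon=0$. Together with Theorem \ref{thm:GG}(1), it shows that $\limsup_{t\downarrow0}t\n{\bar u(t)}_{L^\infty}^2\leq CN\eta$ for every $\eta>0$. Thus $t\n{\bar u(t)}_{L^\infty}^2\to0$ as $t\downarrow0$.

Next we apply Lemma \ref{lemm:mass} with $\eta=\frac1{16}$ to both $\omega$ and $\bar\omega$. We obtain $\delta>0$ such that $\sup_x|\zeta(t)|(B_\delta(x))\leq\frac38$ for small $t$, and hence $m(\zeta(t))\leq\frac38+2N\delta^{-2}$. The scaling $\omega\mapsto\lambda^2\omega(\lambda^2t,\lambda x)$ preserves $N$, the hypotheses and the conclusion, and it replaces $\delta$ by $\delta/\lambda$. We may therefore assume that $2N\delta^{-2}\leq\frac18$. Then there is $0<t_*<\min\{T,\frac18\}$ with
\begin{align}\label{eq:small}
    m(\zeta(t))\leq\frac12,\qquad t\n{\bar u(t)}_{L^\infty}^2\leq\frac1{16}\qquad(0<t\leq t_*).
\end{align}

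\emph{Step 3: absorption.}
By Step 1 and Lemma \ref{lemm:stress}(2), $\zeta$ also satisfies the equation in Lemma \ref{lemm:energy} with
\begin{align*}
    \sigma=w\odot w^\perp,\qquad F=\bar u\odot w^\perp+w\odot\bar u^\perp.
\end{align*}
This $\sigma$ is trace-free, $\n{\sigma}_\M\leq\n{w}_{L^2}^2$, and $\n{F}_{L^2}\leq2\n{\bar u}_{L^\infty}\n{w}_{L^2}$. By \eqref{eq:apriori}, \eqref{eq:small} and the Cauchy--Schwarz inequality, the integral of $\n{F}_{L^2}$ over $(t/2,t)$ is $O(t^{1/2})$. So $F\in L^1(0,t_*;L^2)$, and \eqref{eq:energy} holds for $t<t_*$. We insert $m(\zeta)\leq\frac12$ and
\begin{align*}
    \n{F}_{L^2}Y^{1/2}\leq\tfrac12\n{w}_{L^2}^2+2\n{\bar u}_{L^\infty}^2Y.
\end{align*}
The integral of $\n{w}_{L^2}^2$ is finite and cancels from the two sides. What remains is
\begin{align*}
    Y(t)\leq\int_0^t\big(2+4\n{\bar u(s)}_{L^\infty}^2\big)Y(s)\,ds\leq\frac12\int_0^t\frac{Y(s)}s\,ds\qquad(0<t<t_*).
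\end{align*}
The number $\sup_{0<t<t_*}Y(t)/t$ is finite by \eqref{eq:apriori}, and it is at most half of itself. Therefore $w=0$, and so $\zeta=\curl w=0$, on $(0,t_*)$.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:pf}
Let $\omega$ be a weak solution with bounded mass. The function $M(t):=\n{\omega(t)}_\M$ is bounded and lower semicontinuous on $[0,T)$. We call $t\in(0,T)$ \emph{regular} if $\omega\in C(J;L^1\cap L^\infty)$ for some open interval $J\ni t$. The remaining times form a relatively closed set $\Sigma\subset(0,T)$. Theorem \ref{thm:GG}(2) shows that, for $0\leq a<b\leq T$,
\begin{align}\label{eq:gap}
    (a,b)\cap\Sigma=\emptyset\quad\Longrightarrow\quad\omega(t)=S(t-a)\omega(a)\quad(a<t<b).
\end{align}
If $b<T$, this identity extends to $t=b$ by weak-$*$ continuity. So it is enough to prove that $\Sigma$ is empty.

Suppose that it is not, and set $M^*:=\sup_{t\in\Sigma}M(t)$. We first note that
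\begin{align}\label{eq:max}
    M(t)\leq M^*\qquad\text{whenever }\Sigma\cap(0,t]\neq\emptyset.
\end{align}
Indeed, let $a:=\max(\Sigma\cap(0,t])$. Either $a=t$, or \eqref{eq:gap} and Theorem \ref{thm:GG}(1) give $M(t)\leq M(a)\leq M^*$.

We claim that \emph{every $b\in\Sigma$ with $M(b)>M^*-\frac14$ is a limit of smaller elements of $\Sigma$.} Otherwise $(a,b)\cap\Sigma=\emptyset$ for some $a<b$. Then $\omega(b)=S(b-a)\omega(a)$ belongs to $L^1$, so it has no atoms. By \eqref{eq:max}, $M(t)<M(b)+\frac14$ for all $t>b$. Proposition \ref{prop:local}(2) applies at time $b$ and yields
\begin{align*}
    \omega(t)=S(t-b)\omega(b)=S(t-a)\omega(a)
\end{align*}
for $t>b$ close to $b$. Hence $b$ is regular. This contradiction proves the claim.

Now fix $t_0\in\Sigma$ with $M(t_0)>M^*-\frac14$. By the claim and lower semicontinuity, there is $t'\in\Sigma$ with $t'<t_0$ such that $M>M^*-\frac14$ on $[t',t_0]$. Proposition \ref{prop:local}(1) provides $t_1\in(t',t_0)$ at which $\omega(t_1)$ has no atoms. By \eqref{eq:max}, $M(t)<M(t_1)+\frac14$ for all $t>t_1$. Proposition \ref{prop:local}(2) then shows that all times $t>t_1$ close to $t_1$ are regular. Consequently,
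\begin{align*}
    b:=\min\bigl(\Sigma\cap(t_1,t_0]\bigr)
\end{align*}
exists. It satisfies $M(b)>M^*-\frac14$ and $(t_1,b)\cap\Sigma=\emptyset$, which contradicts the claim. Thus $\Sigma=\emptyset$, and Theorem \ref{thm:main} is proved.\qed

\begin{proof}[Proof of Corollary \ref{cor:approx}]
The time integrals in the hypothesis are Lipschitz in $t$, uniformly in $n$. Hence every subsequence has a further subsequence along which $\omega_n(t)\wto\omega(t)$ for all $t$, where $\omega$ is bounded, weak-$*$ continuous, and $\omega(0)=\mu$. We may also assume that $\sigma[\omega_n]$ converges weakly-$*$ in the dual of $L^1(0,T;C_0)$. Its limit $\sigma$ is trace-free, and $\partial_t\omega-\Delta\omega=\div\div\sigma$.

Lemma \ref{lemm:energy} for $\zeta=\omega-e^{t\Delta}\mu$ and Lemma \ref{lemm:stress}(2) show that $\omega(t)$ has no atoms for almost every $t$. At such a time we argue as in \cite{De}. The nonnegative measures $\omega_n(t)\otimes\omega_n(t)$ converge weakly-$*$ to $\omega(t)\otimes\omega(t)$, which does not charge the diagonal. The function $H_\varphi$ is bounded, is continuous off the diagonal, and tends to zero at infinity. Hence $\mathcal N(\omega_n(t),\varphi)\to\mathcal N(\omega(t),\varphi)$. By dominated convergence $\omega$ satisfies \eqref{eq:integrated}, and Theorem \ref{thm:main} identifies it with $S(\cdot)\mu$.
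\end{proof}

\section{Dipole solutions}\label{sec:dipole}
We turn to non-uniqueness. Fix $\mu$ and $T$, and let $I:=[T/3,2T/3]$. The background velocity $\bar u(t):=K*S(t)\mu$ belongs to $C(I;L^4)$ by the Hardy--Littlewood--Sobolev inequality. For vector-valued distributions we write $f\equiv g$ if $f-g$ vanishes on all smooth, compactly supported, divergence-free fields. Thus gradients are ignored.

Let $\Gamma\geq2$ be an absolute constant, which will be fixed in \eqref{eq:Gamma}. We call a pair $(v,R)$ \emph{admissible} if $v\in C(\R;L^{4/3}\cap L^4)$ is divergence-free, $R\in C(\R;L^1)$ is a symmetric matrix field, both vanish for $t\notin I$, and
\begin{gather}
    \partial_tv-\Delta v+\div(v\otimes v+2\bar u\odot v)\equiv\div R,\label{eq:Reynolds}\\
    \sup_t\n{R(t)}_{L^1}\leq\Gamma^2/2.\label{eq:Rbound}
\end{gather}
We also set $\n{v}_X:=\n{\curl v}_{L^1}+\n{v}_{\dB^0_{2,1}}$. The iteration step reads as follows.

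\begin{prop}\label{prop:step}
Let $(v,R)$ be admissible and let $0<\eta\leq1$. Then there is an admissible pair $(v+w+z,R')$ with the following properties.
\begin{enumerate}
\item $\n{R'}_{L^1_{t,x}}\leq\frac14\n{R}_{L^1_{t,x}}+\eta$.
\item $\n{z(t)}_X+\n{w(t)+z(t)}_{L^{4/3}}\leq\eta$ for all $t$.
\item The field $w(t)$ vanishes for $t$ outside a set $A$ with $|A|\leq\n{R}_{L^1_{t,x}}$. For $t\in A$,
\begin{equation}\label{eq:dipole-bounds}
\begin{split}
    |\curl w(t)|&\leq C\Gamma r(t)^{-2}\one_{B(t)},\\
    \n{\Delta_jw(t)}_{L^2}&\leq C\Gamma\min\bigl\{(2^jr(t))^{1/2},(2^jr(t))^{-1}\bigr\}\qquad(j\in\Z).
\end{split}
\end{equation}
Here $C$ is absolute, $B(t)$ is a ball of radius $r(t)$, and $r:A\to(0,\eta]$ takes finitely many values.
\end{enumerate}
\end{prop}

\subsection{Building blocks}
We recall the Lamb--Chaplygin dipole; see \cite{MvH}. Let $k_0$ be the first positive zero of the Bessel function $J_1$, and define
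\begin{align*}
    \Psi(x):=\frac{2J_1(k_0|x|)}{k_0J_1'(k_0)}\frac{x_2}{|x|}\quad(|x|\leq1),\qquad
    \Psi(x):=x_2-\frac{x_2}{|x|^2}\quad(|x|\geq1).
\end{align*}
The two formulas match to first order on the unit circle. So $U:=\nabla^\perp(\Psi-x_2)$ is Lipschitz, with $U=O(|x|^{-2})$ and $\nabla U=O(|x|^{-3})$ at infinity. Its vorticity $\Omega=-k_0^2\Psi\one_{B_1}$ is Lipschitz, even in $x_1$ and odd in $x_2$. Since $U-e_1=\nabla^\perp\Psi$, we have $(U-e_1)\cdot\nabla\Omega=0$.

Put $b(x):=-\int_{-\infty}^{x_2}\Omega(x_1,s)\,ds$. This function is even and supported in $\overline{B_1}$, and $\curl(be_1)=\Omega$. On the unit circle, $\Psi=0$ and the normal derivative of $\Psi$ is $2x_2$. Green's formula therefore gives $\int b\,dx=\int x_2\Omega\,dx=2\pi$. Rotating $e_1$ to a unit vector $e$, we obtain $U_e$ and $b_e$ with
\begin{align}\label{eq:LC}
    \div(U_e\otimes U_e)\equiv(e\cdot\nabla)U_e,\qquad U_e\equiv b_ee,\qquad\int b_e\,dx=2\pi.
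\end{align}

Fix $\theta\in C_c^\infty((0,1);[0,1])$ with $\int\theta^2=1/(2\pi)$, and let $\Theta(s):=\int_0^s\theta$. Given a length $\ell>0$, choose a smooth radial probability density $\rho$ supported in $B_{\ell/\Gamma}$, and set
\begin{align*}
    \kappa_e(x):=2\pi\int_0^1\theta(s)^2\rho(x-\ell\Theta(s)e)\,ds.
\end{align*}
Then $\kappa_e$ is a smooth probability density supported in $B_{2\ell}$.

For a starting time $t_0$, a starting point $y$ and a radius $0<r\leq\ell/\Gamma$, we define
\begin{equation}\label{eq:block}
\begin{gathered}
    \tau:=\frac{r\ell}\Gamma,\qquad\gamma(t):=y+\ell\,\Theta\Bigl(\frac{t-t_0}\tau\Bigr)e,\\
    W(t,x):=\frac\Gamma r\,\theta\Bigl(\frac{t-t_0}\tau\Bigr)U_e\Bigl(\frac{x-\gamma(t)}r\Bigr),\\
    g(t,x):=\frac{2\pi\Gamma^2}\ell\,\theta'\Bigl(\frac{t-t_0}\tau\Bigr)\rho(x-\gamma(t))\,e.
\end{gathered}
\end{equation}
Thus $W$ is a dipole that is switched on, travels a distance at most $\ell$, and is switched off. The force $g$ supplies and then removes its momentum.

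\begin{lemm}\label{lemm:block}
There is a symmetric matrix field $E\in C(\R;L^1)$, vanishing for $t\notin(t_0,t_0+\tau)$, such that
\begin{align}\label{eq:block-eq}
    \partial_tW-\Delta W+\div(W\otimes W)\equiv g+\div E,\qquad\n{E(t)}_{L^1}\leq C_1\Gamma.
\end{align}
The constant $C_1\geq1$ does not depend on $\Gamma$, $\ell$, $\rho$, $r$, $e$, $y$ or $t_0$. Moreover,
\begin{align}\label{eq:block-mean}
    \int_\R g(t,\cdot)\,dt=\Gamma^2\tau\,\div\bigl(\kappa_e(\cdot-y)\,e\otimes e\bigr).
\end{align}
\end{lemm}
\begin{proof}
We omit the argument $(t-t_0)/\tau$ of $\theta$ and $\theta'$. Since $\gamma'=(\Gamma\theta/r)e$, the first relation in \eqref{eq:LC} shows that the motion of the centre cancels the nonlinear term. The second relation then gives
\begin{align*}
    \partial_tW+\div(W\otimes W)\equiv\frac{\Gamma\theta'}{\tau r}\,b_e\Bigl(\frac{x-\gamma}r\Bigr)e=g+\frac{\Gamma\theta'}\tau f(x-\gamma),
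\end{align*}
where $f:=(r^{-1}b_e(\cdot/r)-2\pi r\rho)e$. The field $f$ is even, has mean zero, is supported in $\overline{B_{\ell/\Gamma}}$, and satisfies $\n{f}_{L^1}\leq Cr$. As $\Delta W=\div(2DW)$, the equation in \eqref{eq:block-eq} holds with
\begin{align*}
    E:=\frac{\Gamma\theta'}\tau(\mathcal Rf)(x-\gamma)-2DW.
\end{align*}
By Lemma \ref{lemm:antidiv},
\begin{align*}
    \n{E(t)}_{L^1}\leq C\,\frac\Gamma\tau\cdot\frac\ell\Gamma\cdot r+2\Gamma\n{\nabla U}_{L^1}\leq C_1\Gamma.
\end{align*}
Finally, an integration by parts in $s$ yields
\begin{align*}
    \int_\R g\,dt&=2\pi\Gamma r\int_0^1\theta'(s)\rho(x-y-\ell\Theta(s)e)\,ds\;e\\
    &=\Gamma r\ell\,(e\cdot\nabla\kappa_e)(x-y)\,e.
\end{align*}
This is \eqref{eq:block-mean}, because $\Gamma r\ell=\Gamma^2\tau$.
\end{proof}

From now on we fix
\begin{align}\label{eq:Gamma}
    \Gamma:=8C_1.
\end{align}
By scaling,
\begin{align}\label{eq:W-norms}
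    \n{W(t)}_{L^{4/3}}\leq C\Gamma r^{1/2},\qquad\n{\nabla W(t)}_{L^2}\leq C\Gamma r^{-1}.
\end{align}
These bounds, Bernstein's inequality and the formula for $\Omega$ show that $W$ satisfies \eqref{eq:dipole-bounds} with $r(t)=r$.

\subsection{Proof of Proposition \ref{prop:step}}
Put $\eta':=\eta/(2+2T)$.

\emph{Step 1: decomposition of the error.}
Write $R^\circ=\left(\begin{smallmatrix}R_1&R_2\\R_2&-R_1\end{smallmatrix}\right)$. To the directions
\begin{align*}
    e=e_1,\quad e_2,\quad(e_1+e_2)/\sqrt2,\quad(e_1-e_2)/\sqrt2
\end{align*}
we assign, in this order, the coefficients $\alpha_e=2R_1^-$, $2R_1^+$, $2R_2^-$, $2R_2^+$, where $s^\pm=\max\{\pm s,0\}$. Then $R+\sum_e\alpha_e\,e\otimes e$ is a multiple of the identity, and $\sum_e\alpha_e\leq2|R|$.

The set $\{\alpha_e(t)\}_{t\in\R}$ is compact in $L^1$. Hence $\alpha_e*\kappa_e\to\alpha_e$ in $C(\R;L^1)$ as $\ell\to0$. We fix a small $\ell$. Next we divide a large square into small squares $Q$ with centres $y_Q$, and approximate $\alpha_e(t)*\kappa_e$ in $C(\R;L^1)$ by the sum $\sum_Q(\int_Q\alpha_e(t)\,dx)\kappa_e(\cdot-y_Q)$. After relabelling, we have finitely many fields
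\begin{align*}
    P_i(x):=\kappa_{e^{(i)}}(x-y_i)\,e^{(i)}\otimes e^{(i)}
\end{align*}
and continuous functions $a_i(t)\geq0$, vanishing outside $I$, such that for all $t$,
\begin{equation}\label{eq:decomp}
\begin{gathered}
    \sum_ia_i(t)\leq2\n{R(t)}_{L^1}\leq\Gamma^2,\\
    \n{\widetilde R(t)}_{L^1}\leq\eta',\qquad\text{where }\widetilde R:=\Bigl(R+\sum_ia_iP_i\Bigr)^\circ.
\end{gathered}
\end{equation}
These objects are now fixed. Below, $C_*$ denotes constants that may depend on them and on $v$ and $\bar u$, but not on the time step $h$.

\emph{Step 2: the dipoles.}
Divide $I$ into intervals $I_k$ of equal length $h$, and set
\begin{align*}
    \tau_{i,k}:=\Gamma^{-2}\int_{I_k}a_i\,dt,\qquad r_{i,k}:=\Gamma\tau_{i,k}/\ell.
\end{align*}
By \eqref{eq:decomp}, $\sum_i\tau_{i,k}\leq h$. So $I_k$ contains pairwise disjoint open intervals $I_{i,k}$ of lengths $\tau_{i,k}$; we discard those of length zero. For small $h$ we have $r_{i,k}\leq\Gamma h/\ell\leq\min\{\eta,\ell/\Gamma\}$.

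On $I_{i,k}$ we place the block \eqref{eq:block} with direction $e^{(i)}$, starting point $y_i$ and radius $r_{i,k}$. Let $w$, $g$ and $E$ now denote the sums of the fields $W$, $g$ and $E$ over all blocks, and let $A:=\bigcup_{i,k}I_{i,k}$. At most one block is active at any time. Hence
\begin{align}\label{eq:w}
    \partial_tw-\Delta w+\div(w\otimes w)\equiv g+\div E,\qquad\n{E(t)}_{L^1}\leq C_1\Gamma\,\one_A(t).
\end{align}
By \eqref{eq:decomp} and \eqref{eq:W-norms},
\begin{align}\label{eq:A}
    |A|\leq2\Gamma^{-2}\n{R}_{L^1_{t,x}},\qquad\sup_t\n{w(t)}_{L^{4/3}}\leq C_*h^{1/2}.
\end{align}
In particular, property (3) holds.

\emph{Step 3: the corrector.}
We define
\begin{align*}
    Z(t):=\int_{-\infty}^t\Bigl(\sum_ia_i(s)\div P_i-g(s)\Bigr)ds,\qquad z:=\mathbb PZ.
\end{align*}
By \eqref{eq:block-mean} and the choice of $\tau_{i,k}$, the integrand has integral zero over each $I_k$. It is supported in a fixed ball, and by \eqref{eq:block} it is bounded in $C^1(\R^2)$ independently of $h$. Therefore $Z$ vanishes for $t\notin I$, and $\sup_t\n{Z(t)}_{C^1}\leq C_*h$. Since $\curl z=\curl Z$ and $\n{z}_{\dB^0_{2,1}}\leq C(\n{Z}_{L^{4/3}}+\n{\nabla Z}_{L^2})$, we get
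\begin{align}\label{eq:z}
    \sup_t\Bigl(\n{z(t)}_X+\n{z(t)}_{L^{4/3}\cap L^4}+\n{DZ(t)}_{L^1}\Bigr)\leq C_*h.
\end{align}
Together with \eqref{eq:A}, this gives (2) for small $h$.

\emph{Step 4: the new error.}
We have
\begin{align*}
    \partial_tz-\Delta z\equiv\div\Bigl(\sum_ia_iP_i-2DZ\Bigr)-g.
\end{align*}
Adding this to \eqref{eq:Reynolds} and \eqref{eq:w}, we see that $v+w+z$ satisfies \eqref{eq:Reynolds} with the symmetric stress $R':=\widetilde R+E+E'$, where
\begin{align*}
    E':=-2DZ+2(\bar u+v)\odot(w+z)+2w\odot z+z\otimes z.
\end{align*}
By H\"older's inequality, \eqref{eq:A} and \eqref{eq:z}, we have $\sup_t\n{E'(t)}_{L^1}\leq C_*h^{1/2}\leq\eta'$ for small $h$. Hence
\begin{align*}
    \n{R'(t)}_{L^1}\leq C_1\Gamma\,\one_A(t)+2\eta'\one_I(t)\leq\Gamma^2/8+1\leq\Gamma^2/2,
\end{align*}
and the new pair is admissible. Integrating in time and using \eqref{eq:A} and \eqref{eq:Gamma}, we obtain
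\begin{align*}
    \n{R'}_{L^1_{t,x}}\leq\frac{2C_1}\Gamma\n{R}_{L^1_{t,x}}+2T\eta'\leq\frac14\n{R}_{L^1_{t,x}}+\eta,
\end{align*}
which is (1).\qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:pf2}
Fix a nonzero divergence-free field $V\in C_c^\infty(\R^2;\R^2)$ and a nonzero function $\beta\in C^\infty(\R)$ supported in $I$. For all small $\lambda>0$, the pair
\begin{align*}
    v_0:=\lambda\beta(t)\Delta V,\qquad R_0:=2\lambda\beta'(t)DV-2Dv_0+v_0\otimes v_0+2\bar u\odot v_0
\end{align*}
is admissible. Let $0<\varepsilon\leq1$. We apply Proposition \ref{prop:step} repeatedly to obtain admissible pairs $(v_n,R_n)$ with $v_{n+1}=v_n+w_n+z_n$, together with sets $A_n$ and radii $r_n(t)$. At step $n\geq0$ we take $\eta\leq2^{-n}\varepsilon$, and we also take $\eta$ at most half of every radius used earlier. Properties (1) and (3) give
\begin{align}\label{eq:geometric}
    |A_n|\leq\n{R_n}_{L^1_{t,x}}\leq L2^{-n},\qquad L:=\max\{4,\n{R_0}_{L^1_{t,x}}\}.
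\end{align}
By (2), $v_n$ converges in $C(\R;L^{4/3})$ to a divergence-free field $v$ that vanishes for $t\notin I$ and satisfies
\begin{align}\label{eq:close}
    \sup_t\n{v(t)-v_0(t)}_{L^{4/3}}\leq2\varepsilon.
\end{align}

We first prove \eqref{eq:exp}. By \eqref{eq:dipole-bounds}, there is an absolute constant $C_2$ with
\begin{align}\label{eq:increments}
    \n{v_{n+1}(t)-v_n(t)}_X\leq C_2\one_{A_n}(t)+2^{-n}.
\end{align}
Hence $\n{v(t)}_X\leq\n{v_0(t)}_X+2+C_2d(t)$, where $d:=\sum_n\one_{A_n}$. If $d(t)>n$, then $t\in A_j$ for some $j\geq n$. So \eqref{eq:geometric} gives $|\{d>n\}|\leq2L2^{-n}$, and \eqref{eq:exp} holds with $c:=(\log2)/(2C_2)$.

For \eqref{eq:weaktype}, fix $t$ with $d(t)<\infty$, and let $n$ run over the indices with $t\in A_n$. Each radius $r_n=r_n(t)$ is at most half of the preceding one. The second bound in \eqref{eq:dipole-bounds} therefore gives $\sum_n\n{\Delta_jw_n(t)}_{L^2}\leq C$ uniformly in $j$. By the first bound, $|\curl\sum_nw_n(t)|\leq Cf$, where $f:=\sum_nr_n^{-2}\one_{B_n}$ and $B_n$ is a ball of radius $r_n$. Given $s>0$, the terms with $r_n^{-2}\leq s/2$ contribute at most $2s/3$ to $f$. It follows that
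\begin{align*}
    |\{f>s\}|\leq\sum_{r_n^2<2/s}\pi r_n^2\leq\frac Cs.
\end{align*}
Since $v_0+\sum_{n\geq0}z_n$ is bounded in $X$, we obtain \eqref{eq:weaktype}.

Next we check the equation. Since $X\subset L^2$, \eqref{eq:geometric} and \eqref{eq:increments} show that $v_n\to v$ in $L^2_{t,x}$. Also $\bar u\odot v_n\to\bar u\odot v$ and $R_n\to0$ in $L^1_{t,x}$. Thus $v$ solves \eqref{eq:Reynolds} with $R=0$. Put $u:=\bar u+v$ and test with $\nabla^\perp\varphi$. This gives
\begin{align*}
    \int_0^T\!\!\int\Bigl(\curl v\,(\partial_t+\Delta)\varphi+\nabla^2\varphi:(u\odot u^\perp-\bar u\odot\bar u^\perp)\Bigr)dx\,dt=0.
\end{align*}
For almost every $t$, the field $v(t)\in L^2$ is divergence-free and has integrable curl, so $v(t)=K*\curl v(t)$. Hence $\omega:=S(\cdot)\mu+\curl v$ has velocity $u$, and $u(t)\in L^2_{\rm loc}$. The mass of $\omega$ is square integrable in time by \eqref{eq:exp}. We add the last identity to the weak formulation for $S(\cdot)\mu$ and use Lemma \ref{lemm:stress}(2). It follows that $\omega$ is a weak solution with datum $\mu$.

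Finally, $\varepsilon$ was arbitrary. By \eqref{eq:close}, the closure in $C(\R;L^{4/3})$ of the set of fields $v$ so obtained contains $\lambda\beta\Delta V$ for all small $\lambda>0$. This set is therefore infinite, and Theorem \ref{thm:sharp} is proved.\qed

\end{document}
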